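\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sh}{\operatorname{Sh}}\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\Sp}{\operatorname{Sp}}\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\CC}{\operatorname{CC}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{The smooth type of monotone Lagrangians in $\CP^n$ of minimal Maslov number $n+1$}
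\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For even $n$ we prove that every monotone Lagrangian in $\CP^n$ of minimal Maslov number $n+1$ is smoothly $s$-cobordant to $\RP^n$. It is therefore diffeomorphic to $\RP^n$ if $n\neq4$. The proof quantises a Legendrian lift of the Lagrangian by a sheaf of spectra. An index formula in Waldhausen's $A$-theory then constrains the normal invariant, and a computation in Burnside rings shows that this constraint forces it to vanish.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and statement of results}

The minimal Maslov number $N_L$ of a closed monotone Lagrangian $L\subset\CP^n$ is at most $n+1$, with equality for $\RP^n$. Biran and Cornea \cite[Section 6.2.5]{BC} asked whether a Lagrangian resembling $\RP^n$ must be diffeomorphic, or even Hamiltonian isotopic, to it. Konstantinov and Smith \cite{KoS} proved that $N_L=n+1$ makes $L$ homotopy equivalent to $\RP^n$. For $n\leq3$ this determines the diffeomorphism type, but in higher dimensions there are many fake projective spaces. We answer the diffeomorphism question in every even dimension other than four.

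\begin{thm}\label{main}
Let $n$ be even, and let $L\subset\CP^n$ be a closed, connected, monotone Lagrangian with $N_L=n+1$. Then $L$ is smoothly $s$-cobordant to $\RP^n$. In particular, if $n\neq4$ then $L$ is diffeomorphic to $\RP^n$.
\end{thm}

The condition $2H_1(L;\Z)=0$ implies monotonicity and $N_L=n+1$ \cite[Section 1.2]{KoS}. Moreover the fake $\RP^4$ of Cappell and Shaneson \cite{CS} is not smoothly $s$-cobordant to $\RP^4$. Hence:

\begin{cor}
A closed connected manifold $L$ of even dimension $n\neq4$ with $2H_1(L;\Z)=0$ has a Lagrangian embedding in $\CP^n$ if and only if it is diffeomorphic to $\RP^n$. The Cappell--Shaneson manifold has no Lagrangian embedding in $\CP^4$.
\end{cor}

The argument of \cite[Corollary 4]{KoS}, with the vanishing of the Maslov class \cite{Kr}, also gives:

\begin{cor}
For even $n\neq4$, every closed connected exact Lagrangian in $T^*\RP^n$ is diffeomorphic to $\RP^n$.
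\end{cor}

We do not settle the case of odd $n\geq5$, or the question of Hamiltonian isotopy. Evenness is needed for the vanishing of a Wall group and of a Gauss class (Lemmas \ref{surgery} and \ref{helix}).

\subsection{Relation to previous works}

Seidel \cite{Se}, Biran \cite{Bi} and Biran--Cornea \cite{BC} determined the mod $2$ cohomology of such Lagrangians. Damian \cite{Da} and Konstantinov--Smith determined the fundamental group and the homeomorphism type of the universal cover. On the smooth side, Ekholm--Kragh--Smith \cite{EKS}, building on Abouzaid \cite{Ab}, constrained the homotopy spheres $\Sigma$ for which $\RP^{4k-1}\#\Sigma$ is Lagrangian in $\CP^{4k-1}$.

The closest results concern exact Lagrangians in cotangent bundles. Abouzaid--\'Alvarez-Gavela--Courte--Kragh \cite{AACK} and Porcelli--Smith \cite{PS} show that their normal invariants are multiples of the Hopf element $\eta$, and so are $2$-torsion. The paper \cite{AACK} relates these invariants to Waldhausen's tube spaces, and is the model for our use of $A$-theory. It relies on generating functions, which are not known to exist for our $L$. Furthermore, a $2$-torsion normal invariant can still be exotic.

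Several of our tools are borrowed. Doubling of microsheaves is due to Guillermou \cite{Gu}, Nadler--Shende \cite{NS} and Kuo--Li \cite{KL}, and Smith theory for sheaves to Treumann \cite{Tr}. Characteristic cycles with values in a $K$-theory spectrum go back to Beilinson \cite{Be}; compare also the index theorem of Dwyer--Weiss--Williams \cite{DWW}. The operation in Section \ref{units} is a component of the cyclotomic trace \cite{BHM}. Its behaviour is closely related to the injectivity of the Hatcher--Waldhausen map, which Rognes \cite{Ro} proved in low degrees.

\subsection{Idea of proof}

The normal invariant of $L$ is represented by a unit $u$ in the stable cohomotopy ring $\pi^0(\RP^n)$. By surgery theory it is enough to show that $u$ comes from the orthogonal group. Let $A=K(\Sph)$ be Waldhausen's $A$-theory of a point. A local system $E$ of finite spectra on a space $X$ has a class $[E]\in A^0(X)$. This applies to stable spherical fibrations, which are the local systems of invertible spectra.

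The Lagrangian $L$ determines a periodic Legendrian $H$ in $J^1\R^{n+1}$, invariant under $C_2=\{\pm1\}$. Holomorphic discs obstruct the trivial local system on $H$, so one should not expect a generating function. Nevertheless we show that $H$ carries a sheaf of spectra of microlocal rank one, and that this sheaf can be made equivariant. An index formula for it gives
\[
u=[\nu]\quad\text{in }A^0(\RP^n)
\]
for some spherical fibration $\nu$.

The rest is homotopy theory. Linearising this identity kills the real $K$-theory degree of $u$. Applying the circle-equivariant trace shows that a certain logarithm vanishes. We compute this logarithm on Burnside rings and find that it is invertible on the cokernel of $J$. These two facts force $u$ to come from the orthogonal group.

\subsection{Structure of the paper}

Section \ref{soft} covers the differential topology and constructs $H$. Section \ref{review} reviews microlocal sheaves and proves the index formula. Section \ref{quant} constructs the sheaf, Section \ref{units} contains the homotopy theory, and Section \ref{proof} proves Theorem \ref{main}.

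\section{Soft concepts}\label{soft}

The case $n=2$ follows from \cite{KoS}. From now on $n\geq4$ is even, $d=n+1$, and $h\colon L\to\RP^n$ is a homotopy equivalence, which exists by \cite[Corollary 2]{KoS}. The real line bundle of the relevant double cover is always denoted by $\gamma$. We write $G$ for the space of units of the sphere spectrum $\Sph$, and $SG$ for its identity component.

\subsection{Normal invariants}

The stable fibre homotopy type of the tangent bundle is a homotopy invariant \cite{At}, and $\widetilde{KO}(\RP^n)\to J(\RP^n)$ is an isomorphism \cite{Ad}. So there is a stable isomorphism $\varphi\colon TL\oplus\R\cong d\gamma$, which we call a \emph{framing}.

For a spectrum $R$ put $R_j(X;-d\gamma)=\pi_j(R\wedge X^{-d\gamma})$. Atiyah duality identifies $R_{-1}(\RP^n;-d\gamma)$ with $R^0(\RP^n)$. A framing therefore defines a class
\[
u(\varphi)=h_*[L,\varphi]\in\pi^0(\RP^n).
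\]
It has degree $\pm1$, so lies in the group of units $[\RP^n,G]$.

\begin{lem}\label{surgery}
If $u(\varphi)$ lies in the image of $[\RP^n,O]$ for some $\varphi$, then $L$ is smoothly $s$-cobordant to $\RP^n$.
\end{lem}
\begin{proof}
After changing the framing we have $u(\varphi)=1$. By the Pontryagin--Thom construction, $h$ is then normally cobordant to the identity. The cobordism has odd dimension $n+1\geq5$. The Whitehead group of $C_2$ vanishes, as do its odd-dimensional Wall groups with non-trivial orientation character \cite[Theorem 13A.1]{Wa}. So surgery on the interior produces an $s$-cobordism.
\end{proof}

\subsection{Gauss classes}

Legendrians $\Lambda\subset S^*M$ are always properly embedded, and $f\colon\Lambda\to M$ denotes the front map. We call $\Lambda$ \emph{generic} if its front lies in the open dense class of topologically stable fronts \cite{Lo}. We use only that $f$ is then finite-to-one and that $\Lambda$ is contained in the conormal set of a Whitney stratification.

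Let $K\subset f^*TM$ be the kernel of the tautological covector. Along $\Lambda$ the contact distribution is $K\otimes\C$, and $T\Lambda$ is a second real form of it. Their stable difference is the \emph{Gauss class} in $[\Lambda,U/O]$. It maps to $T\Lambda-K$ in $\widetilde{KO}(\Lambda)$. Call a generic $\Lambda$ \emph{unfoldable} if its Gauss class vanishes and it has the homotopy type of a complex of dimension less than $\dim\Lambda$.

\begin{lem}\label{unfold}
If $\Lambda$ is unfoldable, there is a generic Legendrian $\widehat\Lambda\cong\Lambda\times\R$ in $S^*(M\times\R)$ which is $\Lambda\times\R$ near one end and $\Lambda_1\times\R$ near the other. Here $\Lambda_1$ is the conormal lift of a cooriented immersed hypersurface.
\end{lem}
\begin{proof}
The map $U(r)/O(r)\to U/O$ is $r$-connected. So $T\Lambda$ is homotopic, through Lagrangian subbundles, to one that projects isomorphically onto $K$. This makes $f$ a cooriented formal immersion of codimension one. Hirsch's theorem deforms it to a genuine immersion, $C^0$-close to $f$. These homotopies give a proper formal Legendrian immersion of $\Lambda\times\R$ which is genuine near the ends. Apply the relative $C^0$-dense $h$-principle for Legendrian immersions \cite{EM}, and perturb to a generic embedding.
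\end{proof}

\subsection{The helix}

The Hopf bundle is flat over $L$. Its holonomy around the generator of $\pi_1(L)$ is $-1$, since a disc of Maslov index $n+1$ has half the area of a line. So $L$ has a connected horizontal double cover $\widetilde L\subset S^{2n+1}$, which is a homotopy sphere. Write $z=q+ip\in\C^d=T^*\R^d$. The Lagrangian $\Gamma=S^1\cdot\widetilde L$ has the Legendrian lift
\[
H=\bigl\{(z,t): z=e^{i\theta}x,\ t=\tfrac12(p\cdot q-\theta),\ \theta\in\R,\ x\in\widetilde L\bigr\}\subset J^1\R^d.
\]
We regard $J^1\R^d$ as an open subset of $S^*M$, where $M=\R^d\times\R$, using the covectors $dt-p\,dq$. Let $T_s$ be translation by $s$ in the $t$-direction, and put $a=\pi/2$ and $T=T_a$. The group $C_2$ acts on $M$ by $q\mapsto-q$, and the induced action on $H$ is free. For a fixed $N>n$ put
\[
\bar H=H/C_2,\qquad M_N=(M\times S^N)/C_2,\qquad H_N=(H\times S^N)/C_2\subset S^*M_N.
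\]
We perturb $\Gamma$ by a small equivariant Hamiltonian isotopy, so that it is real analytic and transverse to $\{q=0\}$, and $H$ and $H_N$ are generic. This does not affect the following properties.

\begin{lem}\label{helix}\leavevmode
\begin{enumerate}[(a)]
\item $H\simeq S^n$ and $\bar H\cong\R\times L$. The function $t$ is proper on $H$ and tends to opposite infinities at its two ends.
\item $TH=H$, and $T_sH\cap H=\emptyset$ for $s\notin a\Z$.
\item Along a path in $H$ from $x$ to $Tx$ the Maslov potential increases by $n+1$. Here the upper sheet of a cusp has the greater potential.
\item $H$ and $H_N$ are unfoldable.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (a) and (b) follow from the formula, because $e^{i\theta}\widetilde L$ meets $\widetilde L$ only for $\theta\in\pi\Z$.

The path in (c) projects to a generator of $\pi_1(\Gamma)$, whose square is a Hopf circle. The Maslov index of a Hopf circle is $d$ times that of the unit circle in $\C$. On the lift of the unit circle $t$ is monotonic, and one upward turn passes two cusps, each from the lower sheet to the upper. So the increase is $2d/2=n+1$.

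Both Gauss classes in (d) are pulled back from a class in $[\bar H,U/O]=[L,U/O]$. Its image $TL\oplus\R-d\gamma$ in $\widetilde{KO}(L)$ is zero, so it comes from $[L,U]=K^{-1}(\RP^n)$. This group vanishes for even $n$. The condition on dimensions follows from (a).
\end{proof}

\section{Microlocal sheaf theory}\label{review}

\subsection{Sheaves and microsheaves}

Sheaves take values in the stable $\infty$-category $\Sp$ of spectra. We use the theory of \cite{KS} in the form given, for such coefficients, in \cite{NS,Ku,KL}. For generic $\Lambda$, let $\Sh_\Lambda(M)$ consist of the sheaves whose microsupport at infinity lies in $\Lambda$. These are weakly constructible.

Microsheaves form a locally constant sheaf of categories $\msh$ on $\Lambda$, with stalk $\Sp$. There is a microlocalisation functor $m\colon\Sh_\Lambda(M)\to\msh(\Lambda)$. It preserves limits and colimits, as do the stalk functors, and its kernel consists of the locally constant sheaves.

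Where the front is an embedded hypersurface, the microstalk $m_xF$ is the fibre of the map from the stalk on the positive side to the stalk on the negative side. Along a path in $\Lambda$, the cohomological degree of the microstalk changes by the change in Maslov potential.

A sheaf or microsheaf is \emph{finite} if its stalks are finite spectra. A microsheaf has \emph{rank one} if its stalks are invertible. By microlocal Morse theory, on a connected manifold a sheaf is finite if and only if it has finite microstalks and one finite stalk.

\begin{lem}\label{germs}
Consider germs at $y\in M$ of finite sheaves in $\Sh_\Lambda$. The inclusion of the constant germs has right adjoint $F\mapsto F_y$. Microlocalisation identifies the germs having $F_y=0$ with the product, over $x\in f^{-1}(y)$, of the categories of finite germs of microsheaves at $x$.
\end{lem}
\begin{proof}
The first statement follows from constructibility. Sato's triangle identifies the fibre of
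\[
\mathcal Hom(F,F')_y\to\bigoplus_x\mu hom(F,F')_x
\]
with $\mathcal Hom(F,\Sph)_y\wedge F'_y$. This vanishes if $F'_y=0$, which proves full faithfulness. Each $x$ is isolated in $f^{-1}(y)$. So the refined microlocal cut-off \cite[Proposition 5.2.3]{KS} represents any microsheaf germ at $x$ by a germ $F\in\Sh_\Lambda$ with no other codirection over $y$. Replace $F$ by the cofibre of $F_y\to F$.
\end{proof}

\subsection{An index formula}

Let $\cA_M$ be the constant sheaf on $M$ with value $A$. Let $\cA_{M,\Lambda}$ be the sheafification of the $K$-theory of finite sheaves in $\Sh_\Lambda$. Let $\cA_\Lambda$ be the sheafification, on $\Lambda$, of the $K$-theory of finite microsheaves. Then
\begin{equation}\label{seq}
\cA_M\longrightarrow\cA_{M,\Lambda}\longrightarrow f_*\cA_\Lambda
\end{equation}
is a cofibre sequence. Indeed, this can be checked on stalks, where it follows from Lemma \ref{germs}, additivity, and the fact that $K$-theory commutes with filtered colimits. As $f$ is proper, the connecting map is adjoint to a map
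\[
e\colon\cA_\Lambda\longrightarrow f^!\cA_M[1]\simeq A\wedge S^{T\Lambda\oplus\R-f^*TM}.
\]
For a finite microsheaf $\mu$ we put $\CC(\mu)=e[\mu]$, a section of the local system on the right.

The sequence \eqref{seq} is natural under pullback by submersions $M'\to M$, and under the inclusion of a union of components of $\Lambda$. Hence so are $e$ and $\CC$.

\begin{lem}\label{index}
Let $M=X\times\R$, and suppose the front lies in $X\times[-c,c]$. Let $F\in\Sh_\Lambda(M)$ be finite, and let $F_\pm$ be the local systems on $X$ given by its two ends. Then the pushforward of $\CC(mF)$ along $\Lambda\to X$ is $\pm([F_+]-[F_-])\in A^0(X)$.
\end{lem}
\begin{proof}
The class $[F]$ is a section of the middle term of \eqref{seq} lifting $[mF]$. Off $X\times[-c,c]$ it is the section $([F_-],[F_+])$ of the first term. So the connecting map, taken with supports in $X\times[-c,c]$, sends $[mF]$ to the coboundary of this pair. The suspension isomorphism identifies the coboundary with the difference. By adjunction, the connecting map is $e$ followed by pushforward.
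\end{proof}

A stable isomorphism $\varphi\colon T\Lambda\oplus\R\cong f^*TM$ trivialises the target of $e$. So it turns a class $b\in A^0(\Lambda)$ into a section $b\cdot\varphi$.

\begin{lem}\label{linear}
If $\Lambda$ is unfoldable then $\msh(\Lambda)\simeq\Loc(\Lambda)$. For each rank one microsheaf $\mu$ there are a stable isomorphism $\varphi$ and a spherical fibration $E$ on $\Lambda$ with $\CC(\mu)=[E]\cdot\varphi$.
\end{lem}
\begin{proof}
Take $\widehat\Lambda$ from Lemma \ref{unfold}. Both $\msh$ and the target of $e$ are locally constant on it. So microsheaves, sections, stable isomorphisms and spherical fibrations all extend from either end, uniquely up to homotopy. By naturality we may therefore assume that $\Lambda$ is the conormal lift of an immersed hypersurface.

A tubular neighbourhood $\Lambda\times(-1,1)\to M$ is a submersion, and the conormal lift of $\Lambda\times0$ is a union of components of the pulled-back Legendrian. This lift is in turn pulled back from the covector $(0,dt)$ in $S^*(-1,1)$. So $\msh=\Loc$ on $\Lambda$, and $e$ is pulled back from the map $A\to A$ for this one-point Legendrian. That map is $\pm\mathrm{id}$ by additivity. Take $\varphi$ to be the derivative of the tubular neighbourhood, and take $E$ to be $\mu$, shifted if necessary to absorb the sign.
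\end{proof}

\subsection{Doubling and wrapping}\label{doubling}

Now take $\Lambda=H$. The translations $T_s$ are a Reeb flow near $\bigcup_sT_sH$. We use two results.
\begin{enumerate}[(i)]
\item \cite{KL} For small $\epsilon>0$ there is a functor $w\colon\msh(H)\to\Sh_{T_{-\epsilon}H\cup T_\epsilon H}(M)$, given locally by $w(mF)=\operatorname{fib}(T_{-\epsilon}F\to T_\epsilon F)$. For $F\in\Sh_H(M)$ it satisfies $\Hom(w\mu,F)\simeq\Hom(\mu,mF)$. Our $w$ differs from that of \cite{KL} by a shift.
\item \cite{GKS,Ku} A non-negative contact isotopy deforms any sheaf through a directed system of sheaves, transporting its microsupport and microstalks. If the isotopy is supported away from $H$, the maps of this system induce equivalences on $\Hom(-,F)$ for $F\in\Sh_H(M)$.
\end{enumerate}
These results are stated for compact Legendrians and compactly supported isotopies. The functor $w$ is constructed locally, and compactness provides a uniform $\epsilon$ and complete flows. So they also apply to $H$ and to $T$-invariant isotopies whose supports are compact modulo $T$.

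\section{Quantising the helix}\label{quant}

Let $\cC\subset\Sh_H(M)$ consist of the sheaves which vanish for large $|q|$. Fix $x\in H$ such that the front is a single embedded sheet near $f(x)$. Using Lemma \ref{linear}, identify $\msh(H)$ with $\Loc(H)$ so that the stalk at $x$ is the microstalk $m_x$.

\subsection{Existence}

\begin{lem}\label{twosheets}
The functor $m\colon\cC\to\Loc(H)$ has a left adjoint $m^L$. For each $E$, the spectrum $m_xm^LE$ is an extension of $E_x$ and $E_x[n]$.
\end{lem}
\begin{proof}
Start with $wE$. First move $T_\epsilon H$ up to $T_{a-2\epsilon}H$. Then move through the links
\[
T_{-\delta}H\cup T_{a-2\delta}H,
\]
with $\delta$ decreasing from $\epsilon$ towards $0$. By Lemma \ref{helix}(b) these links are embedded and disjoint from $H$. So the motion extends to a non-negative $T$-invariant contact isotopy, supported away from $H$ on each compact time interval.

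Let $F_\delta$ be the resulting sheaves. Their microsupports converge to $H$ and they vanish for large $|q|$, so their colimit lies in $\cC$. By Section \ref{doubling} it corepresents $\Hom(E,m-)$, so it is $m^LE$.

Choose points just above and just below $f(x)$. The stalks of $F_\delta$ at these points are eventually constant. Between the points, the front of $F_\delta$ consists of two parallel sheets. So $m_xm^LE$ is an extension of the microstalks along these sheets. The first is $E_x$. The second is the microstalk of $E$ at $T^{-1}x$, shifted by $[-1]$. By Lemma \ref{helix}(c) this is $E_x[n+1][-1]$.
\end{proof}

\begin{prop}\label{equiv}
The functor $m_x\colon\cC\to\Sp$ is an equivalence.
\end{prop}
\begin{proof}
The functor preserves colimits. It is conservative, since $H$ is connected and a locally constant object of $\cC$ is zero. Let $U$ be the local system corepresenting the stalk at $x$, so $U_x=\Sigma^\infty_+\Omega H$. Then $m^LU$ is a compact generator. Hence $\cC$ is the category of modules over
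\[
R=\End(m^LU)=m_xm^LU,
\]
and $m_x$ is the forgetful functor. By Lemma \ref{twosheets}, $R$ is connective and of finite type, with $\pi_0R=\Z$. To prove $R=\Sph$ it suffices to prove $R\wedge k=k$ for every prime field $k$.

Work with sheaves of $k$-modules, and let $\cK$ correspond to the $(R\wedge k)$-module $k$. It is finite and has microlocal rank one. Put $\mathcal E=\mathcal Hom(\cK,\cK)$, and let $\mathsf E$ be its complex of global sections.

The sheaf $T\cK$ also has rank one, so it is a shift of $\cK$. Thus $\mathcal E$ is constructible, $T$-invariant, and zero for large $|q|$. It is therefore bounded, and so is $\mathsf E$. Let $r\geq0$ be the top degree in which $\mathsf E$ has cohomology.

Apply Lemma \ref{twosheets} to the constant local system $k$. The module $m^Lk$ has homotopy $k$ in degrees $0$ and $n$, and nothing else. So there is a cofibre sequence $\cK[n]\to m^Lk\to\cK$. Since $H\simeq S^n$, applying $\Hom(-,\cK)$ gives a cofibre sequence
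\[
\mathsf E\longrightarrow C^*(S^n;k)\longrightarrow\mathsf E[-n].
\]
It follows that $H^{r+n}(S^n;k)$ surjects onto $H^r(\mathsf E)\neq0$, so $r=0$. If the lowest positive homotopy group of $R\wedge k$ were in degree $j$, it would give $H^{j+1}(\mathsf E)=\operatorname{Ext}^{j+1}_{R\wedge k}(k,k)\neq0$. Hence $R\wedge k=k$.
\end{proof}

\subsection{Equivariance}

Choose a regular value $t_0$ of $t|_H$ such that $(0,t_0)$ is not on the front. Let $\sigma$ be the stalk functor at $(0,t_0)$. It is $C_2$-invariant, so it takes equivariant sheaves to spectra with a $C_2$-action.

Suppose that $C_2$ acts in any way on the category of finite spectra. The induced action on complexes of $\F_2$-vector spaces is canonically trivial, since their linear autoequivalences form the discrete group $\Z$. So for an equivariant object $X$, we can regard $X\wedge\F_2$ as a complex of $\F_2[C_2]$-modules. Let $r(X)$ be the dimension of its Tate cohomology $\widehat H^0$. This number is invariant under duality and multiplicative under tensor products. A \emph{free cell} is an equivariant object induced from a sphere.

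\begin{lem}\label{trade}
If $r(X)=1$, then attaching finitely many free cells to $X$ gives an object whose underlying spectrum is invertible.
\end{lem}
\begin{proof}
Attaching free cells does not change $r$. Maps from free cells to $X$ are just elements of the underlying homotopy groups. We can therefore kill these groups from the bottom, until the homology is a lattice concentrated in one degree.

The generator of $C_2$ acts on this lattice with square $\pm1$. If the square were $-1$, the reduction mod $2$ would be free over $\F_2[C_2]$ and $r$ would be zero. So the lattice is a sum of trivial, sign and regular representations. Since $r=1$, exactly one summand is not regular. Kill the others with free cells.
\end{proof}

\begin{prop}\label{sheaf}
There is a finite $C_2$-equivariant sheaf $\cG\in\cC$ of microlocal rank one such that
\[
[\sigma\cG]=[\xi]+j[C_2]\in A^0(BC_2)
\]
for some spherical fibration $\xi$ on $BC_2$ and some integer $j$. Here $[C_2]$ is the class of the double cover.
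\end{prop}
\begin{proof}
Let $\cK$ be the rank one sheaf over $\F_2$ constructed above, which is canonically equivariant. We claim that $r(\sigma\cK)=1$.

Consider the Tate construction of $\mathcal E=\mathcal Hom(\cK,\cK)$, as a sheaf on $M/C_2$. Since $\mathcal E$ is bounded, this construction commutes with stalks and global sections. The Tate sheaf is supported on the fixed line $\{q=0\}$.

At a point $y$ of this line, $C_2$ acts freely on $f^{-1}(y)$. By Lemma \ref{germs}, the cofibre of $\cK_y\to\cK$ is therefore induced from the trivial group near $y$. Induced sheaves contribute nothing to the Tate sheaf, which is thus locally constant along the line. Taking global sections gives
\[
\widehat H^*(C_2;\End\cK)\cong\widehat H^*(C_2;\End\sigma\cK).
\]
But $\End\cK=\F_2$ by Proposition \ref{equiv}. So $r(\sigma\cK)^2=1$, proving the claim.

Under Proposition \ref{equiv}, $\sigma$ is the smash product with a finite spectrum. It is therefore corepresented by a compact object $\mathcal P$, which is equivariant because $\sigma$ is invariant. We have $\mathcal P\wedge\F_2=(\sigma\cK)^\vee\otimes\cK$, so $r(\mathcal P)=1$. Apply Lemma \ref{trade} in the category of compact objects of $\cC$. This produces an equivariant $\cG$ of microlocal rank one.

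Finally, $\cG\wedge\F_2$ is a shift of $\cK$, so $r(\sigma\cG)=1$. Apply Lemma \ref{trade} again, now to the spectrum $\sigma\cG$.
\end{proof}

\section{Units in $A$-theory}\label{units}

This section is independent of symplectic geometry. Its goal is the following.

\begin{prop}\label{homotopy}
Let $n\geq4$ be even and $u\in[\RP^n,G]$. If $u=[\nu]$ in $A^0(\RP^n)$ for some spherical fibration $\nu$, then $u$ lies in the image of $[\RP^n,O]$.
\end{prop}

\subsection{The trace}

The circle-equivariant Dennis trace is a ring map
\[
\tr\colon A\to THH(\Sph)^{hS^1}=\Sph^{BS^1}.
\]
It sends classes in $\pi^0(X)$ to classes on $X\times BS^1$ that are pulled back from $X$. Let $g$ be the spectrum with $g^0(X)=[X,G]$ and $g^1(X)=[X,BG]$. Let $\mathsf t\in\pi^{-1}(BS^1)$ be the circle transfer. For $\nu\in g^1(X)$ we have
\begin{equation}\label{trace}
\tr[\nu]=\pm\,\mathsf t\cdot\nu\in g^0(X\times BS^1).
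\end{equation}
Indeed, on $BG$ the trace is the inclusion of constant loops into the cyclic bar construction of $G$, followed by multiplication; compare \cite{Sc}. The cyclic bar construction is $\Omega^\infty(S^1_+\wedge g)$, and multiplication collapses $S^1$ to a point. Its identification with the free loop space of $BG$ is equivariant and natural in $g$, so it is Atiyah duality for $S^1$, up to sign. The composite is therefore the transfer.

For the rest of this section $k\geq2$ is a power of $2$. The Segal conjecture \cite{Ca} implies that, after $2$-completion, the norm map identifies $\Sigma^\infty_+BC_k$ with the cofibre of inflation $\Sph^{B(C_k/C_2)}\to\Sph^{BC_k}$. Restriction to subgroups corresponds to transfer. The circle transfers identify the inverse limit of these spectra with $\Sigma\Sigma^\infty_+BS^1$ \cite[Section 5]{BHM}. We thus obtain a map of $2$-complete spectra
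\[
\rho\colon\Sph^{BS^1}\longrightarrow\operatorname{holim}_k\Sigma^\infty_+BC_k\simeq\Sigma\Sigma^\infty_+BS^1\longrightarrow\Sigma\Sph,
\]
which kills constants.

A class $y\in[X,SG]$ determines a spherical fibration $\nu_y$ on $\Sigma X$. Define
\[
\psi(y)=\rho\tr([\nu_y]-1)\in\pi^0(X)^\wedge_2.
\]
This is a natural homomorphism, because products of reduced classes vanish on a suspension.

\begin{lem}\label{vanish}
We have $\psi(y)=0$ if $[\nu_y]$ lies in the image of $\pi^0(\Sigma X)$, or if $y$ comes from $[X,SO]$.
\end{lem}
\begin{proof}
In both cases $\tr[\nu_y]$ is pulled back from $\Sigma X$. In the second case this follows from \eqref{trace}. The $J$-homomorphism is a map of spectra, and $\mathsf t$ acts on real $K$-theory as a constant because $\widetilde{KO}{}^{-1}(BS^1)=0$.
\end{proof}

\subsection{Burnside rings}

Let $P$ be a finite $2$-group, and let $\cB(P)$ be its Burnside ring tensored with $\Z_2$. Counting fixed points of a subgroup $Q$ defines the \emph{mark} $\phi_Q\colon\cB(P)\to\Z_2$. By the Segal conjecture, $\pi^0(BP)^\wedge_2=\cB(P)$, and $[BP,SG]$ is the group of elements with $\phi_1=1$.

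\begin{lem}\label{marks}
Let $1\neq Q\leq P$, and let $r$ be the rank of the Frattini quotient of $Q$. There are constants $c_{Q'}\in\mathbb Q_2$ such that, for all $y\in[BP,SG]$,
\[
\phi_Q(\psi(y))=\pm(1-2^{r-1})\log\phi_Q(y)+\sum_{Q'<Q}c_{Q'}\log\phi_{Q'}(y).
\]
\end{lem}
\begin{proof}
By naturality we may take $P=Q$. The left side is a homomorphism from a finitely generated $\Z_2$-module to $\Z_2$, so it is a linear combination of the logarithms of the marks. To find the coefficient of $\log\phi_Q$, take $y$ with $\phi_Q(y)=c$ and all other marks equal to $1$, where $c\neq1$ is very close to $1$. This $y$ is inflated from the Frattini quotient, so we may assume $Q=(\Z/2)^r$. All multiples of $\eta$ below vanish, because $\log c$ is highly divisible by $2$.

The circle $S^1/C_k$ acts on $BC_k$. Integrating over this action defines a derivation $D$ of degree $-1$ on cohomotopy. Modulo $\eta$, the restriction of $\mathsf t$ to $BC_k$ is $D$ applied to the transfer class of $C_k$. The product of that transfer class with $y\in g^0(BQ)$ is the multiplicative norm $N_ky\in\cB(Q\times C_k)$. So by \eqref{trace}, the restriction of $\tr([\nu_y]-1)$ to $BQ\times BC_k$ is
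\[
\pm(N_ky)^{-1}D(N_ky).
\]

The mark of $N_ky$ at $Q\times C_l$ is $c^{k/l}$, for each $l\mid k$, and all its other marks are $1$. The usual formula for the idempotents of a Burnside ring therefore gives
\[
z_k:=\log N_ky=\log c\,\sum_{l\mid k}\ \sum_{K\leq Q\times C_l}\frac{\mu(K,Q\times C_l)}{[Q\times C_l:K]}\,[(Q\times C_k)/K],
\]
where $\mu$ is the M\"obius function. It vanishes unless the quotient by $K$ is elementary abelian, say of rank $i$, and is then $(-1)^i2^{i(i-1)/2}$. So the fractions have denominator at most $2$. Hence $z_k\in4\cB(Q\times C_k)$ and $N_ky=\exp z_k$, and the restricted trace is $\pm Dz_k$.

Terms with $K\cap C_k\neq1$ are inflated from $C_k/C_2$, so $\rho$ ignores them. The remaining terms have $l\leq2$. They form the image, under the inclusion $BC_2\to BC_k$ and the norm map, of a stable class $b\colon BQ_+\to BC_{2+}$ which does not depend on $k$.

The norm map is equivariant for the circle action. By base change for the circle bundle $BC_k\to BS^1$, the action of $D$ on $\Sigma^\infty_+BC_k$ is, modulo $\eta$, the projection to $BS^1$ followed by the circle transfer. So the class of the trace in the inverse limit is, up to sign, the image of $b$ under $BC_2\to BS^1$. There is no $\lim^1$ ambiguity, since the groups involved are compact.

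Thus $\pm\psi(y)$ is the image of $b$ under $BC_2\to\mathrm{pt}$, which is obtained by taking orbit sets. Its mark at $Q$ counts the terms in which $K$ surjects onto $Q$. For $l=1$ there is one such term, with coefficient $1$. For $l=2$ there are $2^r$, namely the graphs of the homomorphisms $Q\to C_2$, each with coefficient $-\frac12$. The total is $(1-2^{r-1})\log c$.
\end{proof}

\subsection{The cokernel of $J$}

Localise at $2$. The unit of real $K$-theory gives the \emph{$KO$-degree} $SG\to BO$. We recall the following facts from \cite[Chapter V]{Ma}.
\begin{enumerate}[(i)]
\item There is a fibration of $H$-spaces $C\xrightarrow{i}SG\to J$, in which $C$ is simply connected with finite homotopy groups.
\item The $KO$-degree factors through a map $J\to BO$ with fibre $\mathrm{Spin}$. Every class of trivial $KO$-degree is the product of a class from $SO$ and a class from $C$.
\item The composite $C\to SG\to G/O$ has a left homotopy inverse.
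\end{enumerate}
In addition, every map $C\to J$ is null-homotopic \cite{HS}. Finally, we need Tornehave's theorem \cite{Ya}: every unit in the integral Burnside ring of a finite $2$-group is the class of the antipodal map of a real representation sphere.

\begin{lem}\label{coker}
Let $X$ be a finite complex, and suppose $y\in[X,SG]$ has trivial $KO$-degree and $\psi(y)=0$. Then, $2$-locally, $y$ comes from $[X,SO]$.
\end{lem}
\begin{proof}
Regard $1+\psi$ as a self-map of $SG$. Maps $C\to J$ are null, so there is a map $\Psi\colon C\to C$ with $i\Psi\simeq(1+\psi)i$. We claim that $\Psi$ is an equivalence.

For a finite $2$-group $P$, identify $[BP,C]$ with its image $C(P)\subset[BP,SG]$. By the Atiyah--Segal completion theorem, the classes of trivial $KO$-degree are those whose marks at cyclic subgroups are all $1$. As $[BP,\mathrm{Spin}]$ is finite, $C(P)$ has finite index among them. So the marks at non-cyclic subgroups identify $C(P)$ with a compact open subset of a finite-dimensional $\mathbb Q_2$-vector space.

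In these coordinates Lemma \ref{marks} makes $\psi$ triangular in the logarithms of the marks. The diagonal entries $\pm(1-2^{r-1})$ are odd, since a non-cyclic $2$-group has $r\geq2$.

If $\psi(v)=0$ with $v\in C(P)$, it follows that all marks of $v$ are $\pm1$. Then $v$ is an integral unit, so by Tornehave's theorem it comes from $[BP,O]$. It is therefore trivial in $[BP,G/O]$, and $v=1$ by (iii). Hence $1+\psi$ is injective on $C(P)$.

The Jacobian determinant of $1+\psi$ is a $2$-adic unit, so this injection preserves Haar measure. Its image is a compact subset of $C(P)$ of full measure, and is thus all of $C(P)$. So every map $BP\to C$ factors through $\Psi$ up to homotopy.

Now $C$ is a retract of $SG$, and $SG$ has the homology of the infinite symmetric group. Passing to Sylow subgroups, every class in $H_*(C;\F_2)$ comes from some $BP$. Therefore $\Psi$ is surjective on mod $2$ homology. By (i) it is an equivalence, as claimed.

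By (ii), write $y=y'\cdot i(v)$ with $y'$ coming from $SO$. Lemma \ref{vanish} gives $\psi(i(v))=0$. Thus $\Psi v$ is trivial, and so is $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{homotopy}]
The classes $[S^1]=-1$ and $[S^\gamma]=1-[C_2]$ are the images of the antipodal maps of $\R$ and $\gamma$, so they come from $[\RP^n,O]$. After multiplying by them, we may assume that $\nu$ is oriented and has virtual rank zero. The ring map $A\to K(\R)\to KO$ then sends $[\nu]$ to $1$. So $u\in[\RP^n,SG]$, and $u$ has trivial $KO$-degree.

Let $\varpi\colon Z\to\RP^n$ be the circle bundle of $\gamma\otimes\C$. Apply $\tr$ to $u=[\nu]$, and pull back along the map $\RP^n\to\RP^n\times BS^1$ given by this bundle. By \eqref{trace},
\begin{equation}\label{transfer}
u=\pm\,\varpi_!\varpi^*\nu\in g^0(\RP^n).
\end{equation}

The space $Z$ is the mapping torus of the antipodal map of $S^n$. It retracts onto a circle, and $Z/S^1=\Sigma Y$ with $Y=S^{n-1}\cup_2e^n$. The fibration $\varpi^*\nu$ is trivial on the circle, so it is the pullback of $\nu_y$ for some $y\in[Y,SG]$. The retraction splits off the reduced cohomology of $\Sigma Y$, naturally in the cohomology theory. So $u=[\nu]$ implies that $[\nu_y]$ comes from $\pi^0(\Sigma Y)$, and hence $\psi(y)=0$.

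The transfer and the collapse $Z\to\Sigma Y$ compose to a stable map $\tau\colon\RP^n\to Y$. By Freudenthal's theorem it is a map of spaces, and \eqref{transfer} says that $u=(y\circ\tau)^{\pm1}$. As $Y$ is $(n-2)$-connected, $\tau$ factors through a map $\RP^n/\RP^{n-2}\to Y$ of mod $2$ Moore spaces. The Euler class of $\gamma\otimes\C$ reduces to $w_1(\gamma)^2$, so the Gysin sequence shows that this map is an isomorphism on mod $2$ cohomology. It is therefore an equivalence.

The group $\widetilde{KO}(\RP^j)$ has order $2^{s(j)}$, where $s(j)$ counts the integers in $[1,j]$ congruent to $0,1,2$ or $4$ mod $8$ \cite{Ad}. The Atiyah--Hirzebruch spectral sequence bounds the order of $\widetilde{KO}(Y)$ by $2^{s(n)-s(n-2)}$. By exactness, $\tau^*$ is injective on $\widetilde{KO}$. So $y$ has trivial $KO$-degree.

The groups $[Y,SG]$ and $[Y,SO]$ are finite $2$-groups. By Lemma \ref{coker}, $y$ comes from $SO$, and hence so does $u$.
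\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Preliminaries}

Take $\cG$ from Proposition \ref{sheaf}. Being equivariant, it descends to a sheaf on $M_N$. Apply Lemma \ref{linear} to its microlocalisation along $H_N$. This expresses the characteristic cycle as $[E_N]\cdot\varphi_N$.

The sphere bundle $H_N\to\bar H$ has a section, because $N>n$. Pull back along this section, and cancel the tangent directions of $S^N$. We obtain a spherical fibration $E$ and a stable isomorphism $\varphi\colon T\bar H\cong d\gamma$ on $\bar H\cong\R\times L$. In particular, $\varphi$ is a framing of $L$. Put $u=u(\varphi)$, and use $h$ to regard $E$ also as a fibration on $\RP^n$.

Choose a small open interval $I$ about $t_0$, such that the front avoids $\{0\}\times\bar I$. Put
\[
M'=\bigl((\R^d\setminus0)/C_2\bigr)\times I\cong\RP^n\times I\times\R,
\]
and let $\bar H_I\subset S^*M'$ be the part of $\bar H$ over $I$. The sheaf $\cG$ descends to a sheaf $\bar\cG$ on $M'$. Over $M'$ the projection from $M_N$ is a submersion. So naturality of $\CC$, followed by pullback along the section, gives
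\begin{equation}\label{cc}
\CC(m\bar\cG)=[E]\cdot\varphi\quad\text{on }\bar H_I.
\end{equation}

\subsection{The main argument}

\begin{prop}\label{geometric}
There is a spherical fibration $\nu$ on $\RP^n$ with $u=[\nu]$ in $A^0(\RP^n)$.
\end{prop}
\begin{proof}
Let $L'\subset\bar H$ be the closed manifold $\{t=t_0\}$, framed by $\varphi$. Let $\pi\colon L'\to\RP^n$ record the direction of $q$. The sheaf $\bar\cG$ vanishes for large $|q|$. For small $|q|$ it is the local system $\sigma\cG$, pulled back from $BC_2$. So Lemma \ref{index} and \eqref{cc} give
\[
\pi_*\bigl([E]\cap[L',\varphi]\bigr)=\pm[\sigma\cG]\quad\text{in }A_{-1}(\RP^n;-d\gamma)=A^0(\RP^n).
\]
On the other hand, the projection formula gives $h_*([E]\cap[L,\varphi])=[E]\,u$.

By Lemma \ref{helix}(a), $L'$ and a distant copy of $L$ cobound a compact region of $\bar H$. Both $E$ and $\varphi$ are defined on this region. The maps $\pi$ and $h$ both classify the double cover, so they extend to a map from the region to $\RP^\infty$. Hence the two classes above have the same image in $A_{-1}(\RP^\infty;-d\gamma)$.

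The first cell of $(\RP^\infty)^{-d\gamma}$ outside $(\RP^n)^{-d\gamma}$ has dimension $0$, and $A$ is connective with $\pi_0A=\Z$. So the two classes differ by a multiple of the attaching class of this cell. That class is the double cover $S^n\to\RP^n$, which is dual to $[C_2]$.

We now use Proposition \ref{sheaf}, shifting $\xi$ if necessary to absorb the sign. Since $[\xi][C_2]=\pm[C_2]$, we obtain
\[
[E]\,u=[\xi]\,(1+j[C_2])
\]
for some integer $j$. Comparing Euler characteristics at a point gives $1+2j=\pm1$. So the last factor is either $1$ or $1-[C_2]=[S^\gamma]$. Take $\nu=E^{-1}\wedge\xi$ or $\nu=E^{-1}\wedge\xi\wedge S^\gamma$ accordingly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{geometric} and \ref{homotopy}, $u(\varphi)$ lies in the image of $[\RP^n,O]$. Lemma \ref{surgery} then gives a smooth $s$-cobordism between $L$ and $\RP^n$. For $n\geq6$ it is a product, by the $s$-cobordism theorem.
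\end{proof}

\end{document}
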